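\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{propos}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\1{{\mathbf 1}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}\par\nopagebreak}

\title{\sf Avalanche exponents for directed stochastic sandpiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract}
We determine, up to constant factors and in every dimension, the tails of the duration, size, area and radius of a stationary avalanche in a class of directed stochastic sandpiles. In the plane we obtain the exponents predicted by Paczuski and Bassler and by Kloster, Maslov and Tang. The starting point is a martingale estimate for coalescence times in drainage networks, applied with the area of the avalanche in the place of time.

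\section{Introduction and results}

\paragraph{The Directed Stochastic Sandpile}
Let $d\ge1$ and $q\ge2$ be integers. The sites of the model are the points $(x,t)\in\Z^d\times\{0,1,\dots\}$, and we call $t$ the row of the site. Each site stores a number of grains in $\{0,\dots,q-1\}$, its height. Let $Q$ be an irreducible stochastic matrix on this set with $Q(i,j)=0$ for $j>i+1$, and let $\pi$ be its stationary law. Let $p$ be a finitely supported probability on $\Z^d$ with mean zero and nonsingular covariance. For $1\le k\le q$, let $\nu_k$ be a probability on $(\Z^d)^k$ whose $k$ marginals all equal $p$.

A site $(x,t)$ of height $i$ processes an incoming grain as follows. Its height becomes $j$ with probability $Q(i,j)$. If $k=i+1-j$ is positive, the site \emph{topples}: it releases $k$ grains to the sites $(x+Z_1,t+1),\dots,(x+Z_k,t+1)$, where $(Z_1,\dots,Z_k)$ is a fresh sample from $\nu_k$. When $Q$ is the cyclic shift $i\mapsto i+1 \bmod q$, this is the usual rule by which a site sheds $q$ grains as soon as it holds $q$. We assume throughout that the rule is truly random, in the following sense.
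\begin{itemize}
\item[$(H)$] Either $Q$ is not the cyclic shift, or there is $z_0\in\Z^d$ such that, under $\nu_q$, the number $\#\{l:Z_l=z_0\}$ is not almost surely constant modulo $q$.
\end{itemize}
The basic example is the \emph{directed Manna model}, in which $q=2$, $Q$ is the cyclic shift and $\nu_2=p\otimes p$. Its planar version has $d=1$ and $p(\pm1)=1/2$. Another example is \emph{directed activated random walk}, in which $q=2$, $Q(0,1)=Q(1,1)\in(0,1)$ and $\nu_2=p\otimes p$.

\paragraph{Main results}
We take the initial heights to be independent with law $\pi$. This distribution is invariant under the addition of grains (see Lemma~\ref{stat}). We give one grain to $(0,0)$ and let $u_t(x)$ be the number of grains released by $(x,t)$ in the resulting \emph{avalanche}. Put
\[
M_t=\sum_xu_t(x),\qquad w_t=\#\{x:u_t(x)>0\}.
\]
The duration, size and area of the avalanche are
\[
T=\inf\{t:M_t=0\},\qquad S=\sum_{t\ge0}M_t,\qquad A=\sum_{t\ge0}w_t .
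\]
The total number of topplings lies between $S/q$ and $S$. The radius $R$ is the supremum of $|x|$ over the sites $(x,t)$ that topple, or $0$ if none does. Here $|\cdot|$ is the maximum norm. We write $\asymp$ for upper and lower bounds with positive constants depending only on the model.

\begin{thm}\label{main}
Assume $(H)$. For integers $n\ge2$, the following estimates hold.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|ccc}
 & d=1 & d=2 & d\ge3\\ \hline
\P(T>n)\ \asymp & n^{-3/4} & n^{-1}(\log n)^{1/2} & n^{-1}\\
\P(S\ge n)\ \asymp & n^{-3/7} & n^{-1/2}(\log n)^{1/4} & n^{-1/2}\\
\P(R\ge n)\ \asymp & n^{-3/2} & n^{-2}(\log n)^{1/2} & n^{-2}\\
\P(A\ge n)\ \asymp & n^{-1/2} & n^{-1/2} & n^{-1/2}\\
\E\, w_n\ \asymp & n^{-1/4} & (\log n)^{-1/2} & 1
\end{array}
\]
\end{thm}

The upper critical dimension is thus $2+1$. Above it, the theorems of Kolmogorov and Yaglom on critical branching processes hold for avalanches.

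\begin{thm}\label{mf}
Assume $(H)$ and $d\ge3$. There is $\gamma\in(0,\infty)$ such that $n\,\P(T>n)\to2/\gamma$, and the law of $M_n/n$ given $T>n$ converges to the exponential law of mean $\gamma/2$.
\end{thm}

The deterministic directed sandpile was solved by Dhar and Ramaswamy \cite{dr}. In its planar version a toppling sends one grain to each side, so $(H)$ fails. An avalanche is then the region between two random walks, like a basin of Scheidegger's drainage network (see \cite{dh}), and the tails of $T$ and $S$ are of order $n^{-1/2}$ and $n^{-1/3}$. In any dimension these avalanches evolve as a voter model, for which the counterpart of Theorem~\ref{mf} is in \cite{bg}.

Pastor-Satorras and Vespignani \cite{pv} found numerically that random topplings lead to different exponents. Paczuski and Bassler \cite{pb} and Kloster, Maslov and Tang \cite{kmt} identified the product stationary state for models of this kind. They then approximated the toppling numbers by a heat equation with noise, and predicted by scaling arguments that the planar distributions of $T$ and $S$ decay with exponents $7/4$ and $10/7$. Later simulations by Alcaraz and Rittenberg \cite{ar} gave about $1.78$ for the first of these; see also \cite{bu}. We know of no earlier proof of either exponent. For activated random walk, avalanches on a directed line, with no transverse direction, were studied in \cite{cr}.

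The column $d=1$ of Theorem~\ref{main} is the prediction of \cite{pb,kmt} stated for tails. The theorem also gives the logarithmic corrections at the critical dimension, and shows that the exponents are universal under $(H)$. For instance, it applies as soon as the planar rule of \cite{dr} is changed so that, with an arbitrarily small positive probability, both grains go to the same uniformly chosen side. We do not obtain point probabilities, nor the existence of limiting constants for $d\le2$.

Our approach comes from the work of Coletti, Fontes and Dias \cite{cfd} on a drainage network with dependent paths. They bound the probability that two paths stay apart for $n$ steps by $Cn^{-1/2}$. The reason is that the gap is a nonnegative martingale which moves at each step with probability bounded below, so that no finer description of the dependence is needed. They use a Skorohod embedding, and a general criterion of Laplace type appears in \cite{csst}. Here the gap is replaced by $M_t$, and two new difficulties arise. a) The martingale has one chance to move for each toppled site, so the estimate controls $A$ and not $T$ (Theorem~\ref{area}). We pass from one to the other by a third moment bound (Proposition~\ref{third}) and a recursion borrowed from Kozma and Nachmias \cite{kn}, in which stationarity substitutes for independence. b) The lower bounds require that the grains of a row be concentrated on few sites (Proposition~\ref{width}). This is hardest for $d=2$, where we follow the local density of grains through logarithmically many scales. That point of view is familiar from the two-dimensional stochastic heat equation \cite{dg}.

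\section{Proof of Theorems~\ref{main} and~\ref{mf}}

We first construct the avalanche and estimate its area. Upper bounds for $T$ and $R$ are derived in Subsection~\ref{up}, and the proof of Theorem~\ref{main} is completed in Subsection~\ref{low}. Theorem~\ref{mf} is proved in Subsection~\ref{high}.

The letters $c,C$ denote positive constants depending only on the model, which may change from line to line. Let $\ell=\max\{|z|:p(z)>0\}$, let $p_t$ be the $t$-fold convolution of $p$, and write $\langle f,f'\rangle=\sum_xf(x)f'(x)$. For real $t\ge1$ put
\[
g(t)=\begin{cases}t^{1/2},&d=1,\\ 1+\log t,&d=2,\\ 1,&d\ge3,\end{cases}
\qquad\qquad\psi(t)=\frac{\sqrt{g(t)}}{t},
\]
and let $g(0)=1$. The function $\psi$ decreases from $\psi(1)=1$ to $0$, and $\psi(\lambda t)\ge\psi(t)/\lambda$ for $\lambda\ge1$. We use the standard bound $\sup_xp_t(x)\le Ct^{-d/2}$ (see \cite[Section 7]{sp}), which gives
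\begin{equation}\label{green}
\sum_{s=0}^t\|p_s\|_2^2\le Cg(t).
\end{equation}
Finally, we abbreviate
\[
\theta(t)=\P(T>t)=\P(M_t>0),\qquad \rho(r)=\P(R\ge r),\qquad a_t=\E\,w_t .
\]

\paragraph{Construction by rows}
We use stacks of instructions, in the manner of Diaconis and Fulton \cite{df}. Each site carries its initial height and a sequence of pairs $(U_n,U_n')$ of uniform variables, all independent. When the site processes its $n$-th grain, it uses $U_n$ to update its height and $U'_n$ to sample the displacements. We call the collection of heights and stacks the \emph{environment}.

The total output of a site to each site of the next row is a nondecreasing function of the number of grains it has processed. By induction on the rows, the final outcome does not depend on the order in which grains are processed (the Abelian property), and leaving some grains unprocessed can only decrease the outputs.

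Let $\F_t$ be generated by the environment in the rows $0,\dots,t-1$. Let $\G_t$ be generated by $\F_t$ together with the initial heights and the variables $U_n$ of row $t$. Thus $\F_t\subset\G_t\subset\F_{t+1}$. The number $N_t(x)$ of grains received by $(x,t)$ is $\F_t$-measurable, and $u_t$ is $\G_t$-measurable. The difference $D_t(x)=u_t(x)-N_t(x)$ is the initial height of the site minus its final height. Let $(h_n)$ be a stationary $Q$-chain and put $v(n)=\E(h_0-h_n)^2$.

\begin{rmk}\label{mart}
Given $\F_t$, the variables $D_t(x)$ are independent, centered and bounded by $q$. They have variances $v(N_t(x))$, and vanish where $N_t(x)=0$. Given $\G_t$, the number of grains in each toppling of row $t$ is known, and different topplings have independent displacements. Hence
\[
\E[u_t\,|\,\F_t]=N_t,\qquad \E[N_{t+1}\,|\,\G_t]=u_t*p,\qquad \E\,u_t=p_t .
\]
Since $\sum_xN_{t+1}(x)=M_t$, the process $(M_t)$ is a nonnegative $(\G_t)$-martingale of mean one. Also $M_t\le q^{t+1}$, and $u_t(x)=N_t(x)=0$ for $|x|>\ell t$.
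\end{rmk}

\paragraph{Successive avalanches}
We need the invariance of the product measure in a form that allows for random inputs. A family $n(x,s)$ of nonnegative integer random variables is \emph{adapted} if each $n(x,s)$ is $\F_s$-measurable. The corresponding \emph{residual environment} consists, at each site $(x,s)$, of the height and the unused instructions after $n(x,s)$ grains have been processed there.

\begin{lemma}\label{stat}
For an adapted family and any $t$, the residual environment in the rows $t,t+1,\dots$ is independent of $\F_t$ and has the law of the original environment in those rows.
\end{lemma}

\pf{Proof}
Given $\F_s$, the numbers $n(x,s)$ are constants. A fixed number of updates preserves the law $\pi$ of the height, and the unused instructions are independent of the new height. So, given $\F_s$, row $s$ of the residual environment has the original law. This row is $\F_{s+1}$-measurable, and the result follows by successive conditioning. $\square$

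\medskip
Number the $M_t$ grains received by row $t+1$ in an $\F_{t+1}$-measurable way, and let each of them start an avalanche in the environment left by its predecessors. The numbers of grains processed in the first $j-1$ of these avalanches form an adapted family. Lemma~\ref{stat} and the Abelian property therefore give the following.

\begin{corol}\label{sum}
From row $t+1$ on, the avalanche is a sum of $M_t$ avalanches, not necessarily independent. Given $\F_{t+1}$, each has the law of the original avalanche translated to its starting site. In particular, for $s,t\ge0$,
\begin{equation}\label{union}
\P(M_{t+1+s}>0\,|\,\F_{t+1})\le M_t\,\theta(s),\qquad a_{t+1+s}\le a_s\le1 .
\end{equation}
\end{corol}

\paragraph{Estimates for the tail of the area}
The next result is our counterpart of the coalescence estimate of \cite{cfd}.

\begin{thm}\label{area}
For every $a>0$, we have $\P(A\ge a)\le C/\sqrt a$. In particular, the avalanche is almost surely finite.
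\end{thm}

It rests on the following lemma, which says that each toppled site contributes a definite amount of fluctuation. This is the only place where $(H)$ is used directly. If $Q$ is not the cyclic shift, we let $z_0$ be any point with $p(z_0)>0$. In both cases $|z_0|\le\ell$. Write $P\varphi(y)=\sum_zp(z)\varphi(y+z)$.

\begin{lemma}\label{noise}
There is $c_1>0$ such that, for all $t\ge0$ and $\varphi:\Z^d\to[0,1]$,
\begin{equation}\label{lap}
\E\big[e^{-\langle u_{t+1},\varphi\rangle}\,\big|\,\G_t\big]\ge e^{-\langle u_t,P\varphi\rangle}\Big(1+c_1\sum_{y:\,u_t(y)>0}\varphi(y+z_0)^2\Big).
\end{equation}
\end{lemma}

\pf{Proof}
If $Q$ is the cyclic shift, let $J$ be the set of positive integers not divisible by $q$. Otherwise let $J$ be the set of all positive integers. We claim that $\inf_{n\in J}v(n)>0$. In the first case $v(n)\ge1$ on $J$. In the second, $v(n)\ge\sum_i\pi(i)(1-Q^n(i,i))$. If the infimum were zero, a sequence of positive powers of $Q$ would converge to the identity, forcing $|\det Q|=1$. By Hadamard's inequality $Q$ would be a permutation matrix. The only irreducible one with $Q(i,j)=0$ for $j>i+1$ is the cyclic shift, so the claim holds.

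We have $e^{-y}\ge1-y+e^{-q}y^2/2$ for $|y|\le q$. Put $F=e^{-\langle N_{t+1},\varphi\rangle}$. By Remark~\ref{mart} and the claim,
\begin{equation}\label{lap1}
\E\big[e^{-\langle u_{t+1},\varphi\rangle}\,\big|\,\F_{t+1}\big]\ge F\Big(1+c\sum_x\varphi(x)^2\,\1\{N_{t+1}(x)\in J\}\Big).
\end{equation}

Now condition on $\G_t$, fix $y$ with $u_t(y)>0$, and single out the first toppling of $(y,t)$. Whatever the displacements in the other topplings are, $N_{t+1}(y+z_0)$ belongs to $J$ with conditional probability at least $c$. For the cyclic shift this is $(H)$, and otherwise it suffices that one grain be displaced by $z_0$. The chosen toppling contributes between $0$ and $q$ to $\langle N_{t+1},\varphi\rangle$. Hence
\[
\E\big[F\,\1\{N_{t+1}(y+z_0)\in J\}\,\big|\,\G_t\big]\ge c\,e^{-q}\,\E[F\,|\,\G_t].
\]
By Jensen's inequality, $\E[F\,|\,\G_t]\ge e^{-\langle u_t,P\varphi\rangle}$. Taking conditional expectations in \eqref{lap1} yields \eqref{lap}. $\square$

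\pf{Proof of Theorem~\ref{area}}
We may assume $a\ge1$. Apply \eqref{lap} with the constant function $\varphi=\lambda\in(0,1]$, take expectations and sum over $t$. This gives
\[
c_1\lambda^2\,\E\sum_{t\ge0}w_te^{-\lambda M_t}\le1-\E e^{-\lambda M_0}\le\lambda .
\]
By the maximal inequality, $\P(\sup_tM_t>1/\lambda)\le\lambda$. Off this event, $A\le e\sum_tw_te^{-\lambda M_t}$. Thus $\P(A\ge a)\le\lambda+e/(c_1\lambda a)$, and we take $\lambda=a^{-1/2}$. $\square$

\subsection{Upper bounds for the duration and the radius}\label{up}

To use Theorem~\ref{area}, we must rule out that many grains travel through few sites.

\begin{propos}\label{third}
For all $t\ge0$, we have $\E\sum_xu_t(x)^3\le Cg(t)$.
\end{propos}

We postpone the proof to the end of the subsection. Let $S_t=\sum_{s\le t}M_s$. For any $K>0$ we have $u\le K\1\{u>0\}+u^3/K^2$ for $u\ge0$, and so
\[
S_{2t}\le KA+K^{-2}\sum_{s\le2t}\sum_xu_s(x)^3 .
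\]
Take $K=L\sqrt{g(t)}$. Proposition~\ref{third} and Markov's inequality show that, for integers $t\ge1$ and all $\epsilon,L>0$,
\begin{equation}\label{SA}
\P\Big(S_{2t}\ge\frac{\epsilon t}{\psi(t)}\Big)\le\P\Big(A\ge\frac{\epsilon}{2L\psi(t)^2}\Big)+\frac{C\psi(t)}{\epsilon L^2}.
\end{equation}
With $L=\epsilon^{-1/5}$, Theorem~\ref{area} bounds the right hand side by $C_1\epsilon^{-3/5}\psi(t)$. It will matter that $3/5<1$.

\paragraph{Duration}
We follow the induction scheme of \cite{kn}. Let $m=\epsilon/\psi(t)$. If $M_{3t}>0$ and $S_{2t}<mt$, then there is a first $s\in[t,2t-1]$ with $0<M_s<m$. The event that $s$ is the first such row belongs to $\F_{s+1}$. These events are disjoint and contained in $\{M_t>0\}$. On each of them, \eqref{union} bounds the conditional probability of $M_{3t}>0$ by $m\theta(t)$. Therefore
\[
\theta(3t)\le C_1\epsilon^{-3/5}\psi(t)+\epsilon\,\theta(t)^2/\psi(t).
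\]
Choose $B\ge1$ so large that $C_1(6B)^{3/5}\le B/6$, and let $\epsilon=1/(6B)$. If $\theta(t)\le B\psi(t)$, then $\theta(3t)\le B\psi(t)/3\le B\psi(3t)$. Since $\theta(1)\le\psi(1)$, the bound holds at all powers of $3$. By monotonicity,
\begin{equation}\label{Tup}
\theta(t)\le C\psi(t),\qquad t\ge1 .
\end{equation}

\paragraph{Radius}
Let $r\ge\ell$ be an integer. We run the avalanche in phases. In phase $0$, every grain that arrives at a site with $|x|\ge r$ is frozen, that is, left unprocessed. The number $Z$ of frozen grains is finite, because the full avalanche is. List them by increasing row, and lexicographically within a row. In phase $j$, for $1\le j\le Z$, we release the $j$-th frozen grain and run its avalanche with no further freezing. By the Abelian property, the phases add up to the full avalanche.

The grains frozen in the rows up to $s$, and their ranks in the list, are $\F_s$-measurable. It follows that the numbers of grains processed before phase $j$ form an adapted family. By Lemma~\ref{stat}, given that the $j$-th frozen grain exists and lies at $(x,s)$, phase $j$ is distributed as a translate of the original avalanche.

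Frozen grains have $|x|<2r$. So if $R\ge3r$, some phase $j\ge1$ topples a site at transverse distance at least $r$ from its starting point. Hence, for every $m>0$,
\begin{equation}\label{Rrec}
\rho(3r)\le\P(Z>m)+\rho(r)\,\E\min(Z,m).
\end{equation}

As in Remark~\ref{mart}, the expected number of grains frozen in row $s$ equals the probability that the random walk with step law $p$ first leaves $\{|x|<r\}$ at time $s$. Thus $\E Z\le1$. By Doob's inequality, the expected number frozen in the rows up to $t$ is at most $Ct/r^2$. A grain can be frozen in a later row only if $M_t>0$, so
\[
\E\min(Z,m)\le Ct/r^2+m\theta(t).
\]
Let $\eta\in(0,1)$, $r^2\ge1/\eta$, $t=\lceil\eta r^2\rceil$ and $m=\eta^2/\psi(r^2)$. By \eqref{Tup}, $\theta(t)\le C\psi(r^2)/\eta$, and hence $\E\min(Z,m)\le C\eta$. Fix $\eta$ so that this is at most $1/18$. Since $\psi(9r^2)\ge\psi(r^2)/9$, we obtain from \eqref{Rrec} that, for all large $r$,
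\[
\frac{\rho(3r)}{\psi(9r^2)}\le\frac9{\eta^2}+\frac12\,\frac{\rho(r)}{\psi(r^2)} .
\]
Iterating, and using monotonicity between consecutive scales, we get
\begin{equation}\label{Rup}
\rho(r)\le C\psi(r^2),\qquad r\ge1 .
\end{equation}

\pf{Proof of Proposition~\ref{third}}
Fix $t$, and put $X_s=N_s*p_{t-s}$ and $Y_s=u_s*p_{t-s}$. For each $x$, the sequence
\[
Y_0(x),\ X_1(x),\ Y_1(x),\ \dots,\ X_t(x),\ Y_t(x)=u_t(x)
\]
is a martingale along $\G_0\subset\F_1\subset\G_1\subset\cdots$, and $\sum_xY_0(x)^3\le q^3$. If $\Delta$ is a sum of independent centered variables $\xi_i$ and $b$ is a constant, then
\begin{equation}\label{cube}
\E(b+\Delta)^3-b^3=3b\sum_i\E\xi_i^2+\sum_i\E\xi_i^3 .
\end{equation}
We apply this conditionally to the two kinds of steps.

{\bf a)} From $X_s(x)$ to $Y_s(x)$, the summands are $D_s(y)k(x-y)$, where $k=p_{t-s}$. So \eqref{cube} is at most
\[
3q^2X_s(x)\|k\|_2^2+q^3\sum_{y:\,N_s(y)>0}k(x-y)^3\le C\|k\|_2^2\,X_s(x).
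\]
After summing over $x$ and taking expectations, this step contributes at most $C\|p_{t-s}\|_2^2$.

{\bf b)} From $Y_s(x)$ to $X_{s+1}(x)$, there is one summand for each toppling of row $s$. Now let $k=p_{t-s-1}$ and $\chi_s=k^2*p-(k*p)^2\ge0$. A toppling of $j$ grains at $y$ gives
\[
\xi=\sum_{l=1}^j\big(k(x-y-Z_l)-(k*p)(x-y)\big),
\]
for which $|\xi|\le q$ and $\E\xi^2\le j^2\chi_s(x-y)\le qj\chi_s(x-y)$. So \eqref{cube} is at most $(3qY_s(x)+q^2)(u_s*\chi_s)(x)$. We sum over $x$, and use the inequalities of Cauchy--Schwarz and Young together with $M_s\le\|u_s\|_2^2$. This step then contributes at most $C\|\chi_s\|_1\,\E\|u_s\|_2^2$. Moreover $\|\chi_s\|_1=\|p_{t-s-1}\|_2^2-\|p_{t-s}\|_2^2$, so that $\sum_{s<t}\|\chi_s\|_1\le1$.

Let $b_t=\max_{s\le t}\E\sum_xu_s(x)^3$, which is finite. Since $\E M_s=1$, the Cauchy--Schwarz inequality gives $\E\|u_s\|_2^2\le b_t^{1/2}$ for $s\le t$. Adding up the contributions for each terminal row up to $t$, and using \eqref{green}, we find $b_t\le Cg(t)+Cb_t^{1/2}$. The result follows. $\square$

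\subsection{Lower bounds and the size}\label{low}

The remaining estimates of Theorem~\ref{main} follow from the next one, which we prove after drawing its consequences.

\begin{propos}\label{width}
For all $t\ge0$, we have $a_t\le Cg(t)^{-1/2}$.
\end{propos}

By H\"older's inequality, $1=\E M_t\le a_t^{2/3}\big(\E\sum_xu_t(x)^3\big)^{1/3}$. With Proposition~\ref{third}, this gives the matching lower bound for $a_t$.

At most $Cw_s$ sites of row $s+1$ receive a grain, so $\E(M_{s+1}-M_s)^2\le Ca_s$ by Remark~\ref{mart}. Hence, for $t\ge1$,
\begin{equation}\label{second}
\E M_t^2\le q^2+C\sum_{s<t}g(s)^{-1/2}\le C/\psi(t).
\end{equation}
It follows that $\theta(t)\ge(\E M_t)^2/\E M_t^2\ge c\psi(t)$, which matches \eqref{Tup}.

For the radius, take $t=\lceil C'r^2\rceil$, with $C'$ so large that $\sum_{|x|\ge r}p_t(x)\ge1/2$ for all $r\ge1$. The variable $\sum_{|x|\ge r}u_t(x)$ has mean at least $1/2$ and is at most $M_t$. By \eqref{second}, it is positive with probability at least $c\psi(r^2)$. This matches \eqref{Rup}.

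For the size, let $S'=\sum_{s=t}^{2t-1}M_s$. It has mean $t$, it vanishes unless $M_t>0$, and $\E(S')^2\le Ct^2/\psi(t)$ by \eqref{second}. Thus
\[
t\le\frac{\epsilon t}{\psi(t)}\,\theta(t)+\Big(\frac{Ct^2}{\psi(t)}\Big)^{1/2}\,\P\Big(S'\ge\frac{\epsilon t}{\psi(t)}\Big)^{1/2}.
\]
By \eqref{Tup}, we can fix $\epsilon>0$ so that the first term is at most $t/2$ for all $t\ge1$. Then
\begin{equation}\label{Slow}
\P\big(S_{2t}\ge\epsilon t/\psi(t)\big)\ge c\psi(t).
\end{equation}
In the other direction, $S=S_t$ when $M_t=0$, and $\E S_t=t+1$. So $\P(S\ge\epsilon t/\psi(t))\le\theta(t)+2\psi(t)/\epsilon$. We have shown that
\[
\P\big(S\ge\epsilon t^2/\sqrt{g(t)}\,\big)\asymp\sqrt{g(t)}/t .
\]
The thresholds increase to infinity with bounded successive ratios. Solving for $t$ gives the three estimates for $S$ in Theorem~\ref{main}.

Finally, insert \eqref{Slow} into \eqref{SA}, with $L$ a large constant. We get $\P(A\ge c'\psi(t)^{-2})\ge c\psi(t)$ for some $c'>0$ and all $t\ge1$, and hence $\P(A\ge n)\ge cn^{-1/2}$. Together with Theorem~\ref{area}, this establishes Theorem~\ref{main}.

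\pf{Proof of Proposition~\ref{width}}
We treat the three ranges of $d$ separately.

\medskip{\bf Part I}

For $d\ge3$, the claim is contained in \eqref{union}.

\medskip{\bf Part II}

For $d=1$ and $t\ge1$, the bounds \eqref{Tup} and \eqref{Rup} give
\[
a_t\le(2\sqrt t+1)\,\theta(t)+\sum_{|x|>\sqrt t}\rho(|x|)\le Ct^{-1/4}.
\]

{\bf Part III}

Let $d=2$. For an integer $r\ge2$, let $\kappa$ be the uniform probability on $\{x\in\Z^2:|x|\le r\}$. The next lemma says that in row $r^4$ a typical grain sees a density of order at least $\sqrt{\log r}$ at scale $r$.

\begin{lemma}\label{cluster}
For every $\delta>0$ there are $\epsilon>0$ and $r_0$ such that, if $r\ge r_0$, $t=r^4$ and $1\le K\le\epsilon\sqrt{\log r}$, then
\[
\Phi:=\E\sum_xK\big(1-e^{-(u_t*\kappa)(x)/K}\big)\le\delta .
\]
\end{lemma}

Let $t=r^4$, and tile $\Z^2$ by squares $\Lambda$ of $r^2$ sites. Write $u_t(\Lambda)=\sum_{y\in\Lambda}u_t(y)$. In Corollary~\ref{sum}, consider the avalanches started by the grains that row $t$ releases from $\Lambda$. Together they topple at most $Cr^2$ sites of row $t+1+r$, because $p$ has finite range. Given $\F_{t+1}$, each topples $a_r$ such sites on average. Hence
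\[
a_{t+1+r}\le\E\sum_\Lambda\min\{a_ru_t(\Lambda),Cr^2\}\le C\,\E\sum_x\min\{a_r(u_t*\kappa)(x),1\},
\]
where we used that $(u_t*\kappa)(x)\ge u_t(\Lambda)/(9r^2)$ for $x\in\Lambda$.

If $Ka_r\le1$, then $\min\{a_ry,1\}\le2(1-e^{-y/K})$ for $y\ge0$. The sequence $(a_s)$ is nonincreasing by \eqref{union}, and $r^5\ge t+1+r$. So $a_{r^5}\le C_2\Phi/K$, with $C_2$ depending only on the model.

Apply Lemma~\ref{cluster} with $\delta=1/(\sqrt5\,C_2)$ and $K=\min\{1/a_r,\epsilon\sqrt{\log r}\}$, which is at least $1$ for large $r$. We obtain, for all large $r$,
\[
a_{r^5}\sqrt{\log r^5}\le\max\big\{a_r\sqrt{\log r},\,1/\epsilon\big\}.
\]
Thus $a_r\sqrt{\log r}$ is bounded along a sequence $r_1,r_1^5,r_1^{25},\dots$. By monotonicity of $(a_s)$, it is bounded over all $r$. $\square$

\pf{Proof of Lemma~\ref{cluster}}
For $0\le s\le t$, put
\[
k_s=\kappa*p_{t-s},\qquad Y_s=u_s*k_s,\qquad \Phi_s=\E\sum_xK\big(1-e^{-Y_s(x)/K}\big).
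\]
Then $0\le\Phi_s\le\E M_s=1$ and $\Phi_t=\Phi$. For $s<t$, let $\tilde k_s=k_{s+1}(\cdot-z_0)$. Define a probability $\hat\P_s$ on triples consisting of an environment and two points $x,y\in\Z^2$ by
\[
\hat\E_s[f]=\E\sum_{x,y}u_s(y)\,\tilde k_s(x-y)\,f(x,y).
\]
For each $x$, apply Lemma~\ref{noise} with $\varphi(y)=k_{s+1}(x-y)/K$, for which $P\varphi(y)=k_s(x-y)/K$. Summing over $x$, we get
\begin{equation}\label{drop}
\Phi_s-\Phi_{s+1}\ge\frac{c_1}K\,\hat\E_s\Big[\frac{\tilde k_s(x-y)}{u_s(y)}\,e^{-Y_s(x)/K}\Big].
\end{equation}
In particular, $\Phi_s$ is nonincreasing.

Suppose that $\Phi>\delta$, so that $\Phi_s>\delta$ for all $s\le t$. Let $L\ge1$ and $n=t-s\ge r^2$. We estimate the three factors in \eqref{drop}.

First, $k_s$ is an average of translates of $\tilde k_s$ by vectors of norm at most $2\ell$. Such a translation changes $\kappa$ by at most $C/r$ in the norm $\|\cdot\|_1$, so $\|k_s-\tilde k_s\|_1\le C/r$. Since $K(1-e^{-Y/K})\le Y(\1\{Y\le LK\}+1/L)$ for $Y\ge0$, it follows that
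\[
\delta<\Phi_s\le\hat\P_s\big(Y_s(x)\le LK\big)+1/L+C/r .
\]
Second, by Proposition~\ref{third},
\[
\hat\P_s\big(u_s(y)>L\sqrt{\log r}\,\big)\le\frac{\E\sum_yu_s(y)^3}{L^2\log r}\le\frac C{L^2}.
\]
Third, under $\hat\P_s$ the vector $x-y$ has law $\tilde k_s$, whose second moment is at most $Cn$. Distinguishing whether or not $|x-y|>L\sqrt n$, we find
\[
\hat\P_s\Big(\tilde k_s(x-y)<\frac1{L^3n}\Big)\le\frac C{L^2}+\frac{(2L\sqrt n+1)^2}{L^3n}\le\frac CL .
\]

Choose $L$ and $r_0$ large, depending only on $\delta$ and the model. For $r\ge r_0$, the three bounds
\[
Y_s(x)\le LK,\qquad u_s(y)\le L\sqrt{\log r},\qquad \tilde k_s(x-y)\ge1/(L^3n)
\]
then hold together with $\hat\P_s$-probability at least $\delta/2$. Summing \eqref{drop} over $r^2\le n\le r^4$ gives
\[
1\ge\frac{c_1\delta e^{-L}}{2L^4K\sqrt{\log r}}\sum_{n=r^2}^{r^4}\frac1n\ge\frac{c_1\delta e^{-L}}{L^4}\,\frac{\sqrt{\log r}}K .
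\]
This contradicts $K\le\epsilon\sqrt{\log r}$ if we take $\epsilon<c_1\delta e^{-L}L^{-4}$. $\square$

\subsection{Exact asymptotics above the critical dimension}\label{high}

Let $d\ge3$, and put $M_{-1}=1$. The conditional variance of $M_t-M_{t-1}$ given $\F_t$ is $W_t=\sum_xv(N_t(x))$, which is at most $q^2M_{t-1}$. For a branching process, it would be a constant multiple of $M_{t-1}$. We show below that this is asymptotically true here.

\begin{lemma}\label{rate}
There is $\gamma\in(0,\infty)$ such that $\E|W_t-\gamma M_{t-1}|\to0$ as $t\to\infty$.
\end{lemma}

\pf{Proof of Theorem~\ref{mf}}
Fix $\lambda>0$, on which the error terms may depend. For $-1\le s\le t$, define $\lambda_s$ by $1/\lambda_s=t/\lambda+\gamma(t-s)/2$. Then $\lambda_s\le\lambda/t$ and $\lambda_{s-1}=\lambda_s-\gamma\lambda_s^2/2+O(t^{-3})$, uniformly in $s$. At most $M_{s-1}$ sites of row $s$ receive a grain. By Remark~\ref{mart}, expanding the logarithm of the Laplace transform at each of them gives
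\[
\log\E\big[e^{-\lambda_sM_s}\,\big|\,\F_s\big]=-\lambda_sM_{s-1}+\tfrac12\lambda_s^2W_s+O(t^{-3})M_{s-1}.
\]
The exponential is $1$-Lipschitz on $(-\infty,0]$, so
\[
\big|\E e^{-\lambda_sM_s}-\E e^{-\lambda_{s-1}M_{s-1}}\big|\le\frac{\lambda^2}{2t^2}\,\E|W_s-\gamma M_{s-1}|+O(t^{-3}).
\]
By Lemma~\ref{rate}, the sum of these errors over $0\le s\le t$ is $o(1/t)$. Hence
\begin{equation}\label{lt}
\lim_{t\to\infty}t\,\E\big[1-e^{-\lambda M_t/t}\big]=\lim_{t\to\infty}t\,(1-e^{-\lambda_{-1}})=\frac\lambda{1+\gamma\lambda/2}.
\end{equation}
Letting $\lambda\to\infty$ shows that $\liminf t\theta(t)\ge2/\gamma$.

For the upper bound, fix $\eta>0$. By \eqref{union} and \eqref{Tup}, there is $b=b(\eta)>0$ such that
\[
\theta(t+1+\lceil\eta t\rceil)\le\E\min\{1,bM_t/t\}\le\frac{\E[1-e^{-\lambda M_t/t}]}{1-e^{-\lambda/b}},
\]
the last step by concavity. Multiply by $t$, and let $t\to\infty$, then $\lambda\to\infty$, then $\eta\to0$. Since $\theta$ is monotone, we get $\limsup t\theta(t)\le2/\gamma$.

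Dividing \eqref{lt} by $t\theta(t)$, we conclude that $\E[e^{-\lambda M_t/t}\,|\,T>t]\to(1+\gamma\lambda/2)^{-1}$. This is the Laplace transform of the exponential law of mean $\gamma/2$. $\square$

\pf{Proof of Lemma~\ref{rate}}
Let $\gamma_t=\E W_t$ and $a'_t=\E\,\#\{x:N_t(x)>0\}$. By Corollary~\ref{sum}, the sequence $(a_t')$ is nonincreasing. Call its limit $a'_\infty$.

Fix an integer $L\ge1$, let $t>L$ and put $s=t-L$. Decompose the avalanche from row $s$ on into $M_{s-1}$ avalanches, as in Corollary~\ref{sum}. Let $N^j(x)$ be the number of grains that the $j$-th one brings to $(x,t)$, and let $W^j=\sum_xv(N^j(x))$. If $k(x)$ is the number of $j$ with $N^j(x)>0$, then
\[
\Big|v(N_t(x))-\sum_jv(N^j(x))\Big|\le2q^2\,\big(k(x)-\1\{k(x)>0\}\big).
\]
Summing over $x$ and taking expectations, we obtain
\begin{equation}\label{overlap}
\E\Big|W_t-\sum_jW^j\Big|\le2q^2(a'_L-a'_t).
\end{equation}

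Write $C_L$ for constants that may also depend on $L$. Given $\F_s$, each $W^j$ has mean $\gamma_L$ and is bounded by $C_L$. It is a function of the environment within transverse distance $2\ell L$ of its starting site. Indeed, $N^j(x)$ vanishes when $x$ is farther than $\ell L$ from that site, and each partial sum $N^1(x)+\dots+N^i(x)$ is determined by the environment within distance $\ell L$ of $x$. Therefore
\[
{\rm Var}\Big(\sum_jW^j\,\Big|\,\F_s\Big)\le C_L\sum_{|y-y'|\le4\ell L}N_s(y)N_s(y')\le C_L\|u_{s-1}\|_2^2 .
\]
As $d\ge3$, the expectation of the right hand side is at most $C_L$, by Proposition~\ref{third}. Also $\E(M_{t-1}-M_{s-1})^2\le q^2L$. So the variable $\sum_jW^j-\gamma_LM_{t-1}$ has second moment at most $C_L$. It vanishes unless $M_{s-1}>0$. By the Cauchy--Schwarz inequality, its $L^1$ norm is at most $(C_L\theta(s-1))^{1/2}$, which tends to $0$ as $t\to\infty$. With \eqref{overlap}, this gives
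\[
\limsup_{t\to\infty}\E|W_t-\gamma_LM_{t-1}|\le2q^2(a'_L-a'_\infty).
\]

The same bound holds for $\limsup_t|\gamma_t-\gamma_L|$, and it tends to $0$ as $L\to\infty$. Hence $\gamma_t$ converges to a finite limit $\gamma$, and $\E|W_t-\gamma M_{t-1}|\to0$. Finally, \eqref{Tup} gives $1+\sum_{i=0}^t\gamma_i=\E M_t^2\ge1/\theta(t)\ge ct$, so $\gamma>0$. $\square$

\end{document}
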